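\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}

\begin{document}

\title{Self-contact at the end of the branches of rotating solutions for the generalized surface quasi-geostrophic equations}
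\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Castro, C\'ordoba and G\'omez-Serrano constructed $m$-fold rotating patches close to the disk for the generalized surface quasi-geostrophic equation with $\al\in[1,2)$. We follow these branches to their end. For every $\al\in[1,2)$ and every $m\ge2$, the branch continues through analytic patches and accumulates at a rotating patch that touches itself. The patches do not collapse, the angular velocity stays away from $0$ and $\infty$, and the tips stay smooth. Every singular point of the limit, other than possibly the center, is a crossing at a right angle. For large $m$ the boundary never reaches the center.
\end{abstract}

\section{Introduction}

The subject of this paper is the generalized surface quasi-geostrophic equation (gSQG)
\begin{align*}
\pa_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp(-\Delta)^{-1+\frac\al2}\theta,\qquad (t,x)\in\R\times\R^2,
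\end{align*}
in the range $1\le\al<2$. The value $\al=1$ gives the SQG equation, and $\al=0$ would give the 2D Euler equation. We study V-states, that is, solutions which are the indicator function of a rigidly rotating set. Our aim is to determine how the families of V-states that start at the disk end.

For the Euler equation, $m$-fold V-states were computed by Deem and Zabusky \cite{DZ} and constructed near the disk by Burbea \cite{Bu} and by Hmidi, Mateu and Verdera \cite{HMV}. Hassainia and Hmidi \cite{HH} treated $0<\al<1$. Castro, C\'ordoba and G\'omez-Serrano \cite{CCG} covered $1\le\al<2$ and showed that the solutions near the disk are smooth and convex. They later proved analyticity \cite{CCG2}. G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} proved that a simply connected V-state with $C^1$ boundary and nonpositive angular velocity is a disk. A recent account of the field is given by Hmidi \cite{Hm}.

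Far from the disk, the Euler case is the best understood. The computations of Wu, Overman and Zabusky \cite{WOZ} indicate that for $m\ge3$ the branches end in patches whose outermost points are right-angle corners. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the branches globally. Wang, Zhang and Zhou \cite{WZZ} showed that the singular points of Lipschitz V-states are right-angle corners, and Huang, Tong and Zheng \cite{HTZ} constructed V-states with such corners for $m\ge12$, without connecting them to the disk. For gSQG, Bai, Xue and Xue \cite{BXX} found traveling pairs in contact, with corners, for $\al<1$, and proved that no such pairs of graph type exist for $\al\ge1$. To our knowledge, the published results on the branches of \cite{CCG} concern a neighborhood of the disk.

We show that for $\al\ge1$ the ending differs from the one predicted for the Euler equation. No corner forms at the outermost points. Instead, two different parts of the boundary come together.

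\subsection{The contour equation and its variation}

From now on $1\le\al<2$, $\ga=2-\al$ and $K(x)=|x|^{-\al}$. We identify $\R^2$ with $\mathbb C$, write $x^\perp=ix$, and use $(r,\theta)$ for polar coordinates. A bounded open set $D$ is a \emph{V-state} with angular velocity $\Omega$ if, for some constant $\mu$,
\begin{align}\label{eq:V}
\Psi:=K*\one_D+\frac\Omega2|x|^2-\mu=0\quad\text{on }\pa D .
\end{align}
The physical angular velocity is $C(\al)\Omega$, where $C(\al)K$ is the kernel of $(-\Delta)^{-1+\al/2}$. Dilating $D$ by $\lambda$ multiplies $\Omega$ by $\lambda^{-\al}$.

Let $D$ be smooth, with outer normal $n$. If $D$ and a point $x\in\pa D$ are moved by the flow of a smooth field $X$, a change of variables shows that the derivative of $K*\one_D(x)+\frac\Omega2|x|^2$ is
\begin{align}\label{eq:J}
\cJ[X](x)&=\int_D\dv_y\big[K(x-y)(X(y)-X(x))\big]dy+\Omega\,x\cdot X(x)\\
&=\int_{\pa D}K(x-y)(X(y)-X(x))\cdot n(y)\,d\sigma(y)+\Omega\,x\cdot X(x).\nonumber
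\end{align}
Suppose that $\pa D$ is a Jordan curve of length $2\pi$, with counterclockwise arclength parametrization $z(s)$ and normal $n=e^{i\beta(s)}$. Taking $X$ tangent, we see that \eqref{eq:V} is equivalent to
\begin{align}\label{eq:F}
F:=\int_{-\pi}^{\pi}K(\delta_tz)\sin(\delta_t\beta)\,dt+\Omega\,z\cdot z'=0,\qquad \delta_tf(s):=f(s)-f(s-t).
\end{align}
For a V-state, the tangential part of $X(x)$ therefore drops out of \eqref{eq:J}, and $\cJ[X]=\cL(X\cdot n)$, where
\begin{align*}
\cL f(x)=\int_{\pa D}K(x-y)\big(f(y)-f(x)\,n(x)\cdot n(y)\big)d\sigma(y)+\Omega\,(x\cdot n(x))f(x).
\end{align*}
Since $\cJ[x^\perp]=0$, we obtain
\begin{align}\label{eq:h}
\cL h=0,\qquad h:=x^\perp\cdot n=-z\cdot z'.
\end{align}

\subsection{Functional spaces}

Fix $m\ge2$. Let $H_m$ be the space of real $2\pi/m$-periodic functions in $H^1(\R/2\pi\Z)$, and $X_m$ the subspace of odd ones. To $\phi\in H_m$ we associate $\beta=s+\phi$ and the closed curve $z$ of mean zero with $z'=ie^{i\beta}$. It satisfies $z(s+2\pi/m)=e^{2\pi i/m}z(s)$, and also $z(-s)=\overline{z(s)}$ if $\phi$ is odd. Let $\cU\subset H_m$ be the open set on which $\inf_{s,\,0<|t|\le\pi}|\delta_tz|/|t|>0$. We regard \eqref{eq:F} as an equation $F(\Omega,\phi)=0$ on $\R\times\cU$. The disk is $\phi=0$. The curves are not required to be star-shaped.

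Let $S=\{0<\theta<\pi/m\}$, and let $G$ be the group generated by the reflections in the sides of $S$.

\begin{defi}
A V-state is \emph{monotone} if it is a smooth $G$-invariant Jordan domain such that $\Gamma=\pa D\cap S$ is an arc from a point $P_+=r_+>0$ to a point $P_-=r_-e^{i\pi/m}$, $r_->0$, and $h>0$ on $\Gamma$. Then $\Gamma=\{\theta=\Theta(r),\ r_-<r<r_+\}$. The images of $P_+$ under $G$ are the \emph{tips}, and those of $P_-$ are the \emph{valleys}. The V-state is \emph{normalized} if $r_+=1$.
\end{defi}

\subsection{Theorems and outline of the proofs}

Put
\begin{align*}
\Omega_k=\int_{-\pi}^\pi\frac{\cos t-\cos kt}{|2\sin(t/2)|^{\al}}\,dt .
\end{align*}
Up to the factor $C(\al)$ and a sign convention, these are the bifurcation values computed in \cite{CCG}, where they are shown to be strictly monotone in $k$. Let $\cC_m$ be the connected component of $(\Omega_m,0)$ in the closure, relative to $\R\times(\cU\cap X_m)$, of the set of solutions with $\phi\neq0$. Up to dilations, it contains the local branch of \cite{CCG}. In Section \ref{sec:branch} we prove the following.

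\begin{theorem}\label{thm:branch}
Let $1\le\al<2$ and $m\ge2$. The set $\cC_m$ is path-connected and not compact. Each of its points other than $(\Omega_m,0)$ is, possibly after a rotation by $\pi/m$, a monotone V-state with real analytic boundary.
\end{theorem}

Sections \ref{sec:reg} to \ref{sec:end} contain the proof of the main result.

\begin{theorem}\label{thm:end}
Let $1\le\al<2$ and $m\ge2$. Take any sequence in $\cC_m$ that leaves every compact subset, and let $D_j$ be the corresponding normalized monotone V-states. Along a subsequence, $D_j$ converges in $L^1$ to a V-state $D_*$, the boundaries converge in the Hausdorff distance, and the angular velocities converge to some $\Omega_*\in(0,\infty)$. There is a \textbf{nonempty} closed set $\Sigma\subset\pa D_*$ with the following properties.
\begin{enumerate}
\item Outside $\Sigma$, the boundary $\pa D_*$ is a $C^\infty$ curve and the convergence is smooth. The tips are not in $\Sigma$. Neither are the limits of the valleys, unless they are at the origin.
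\item Each point of $\Sigma\setminus\{0\}$ is isolated and lies on an axis of symmetry. Near it, $\pa D_*$ consists of two $C^1$ arcs that cross at a right angle, and $D_*$ fills two opposite quadrants.
\item If $0\in\Sigma$, then either $\pa D_*$ consists near $0$ of $m$ arcs of class $C^1$ that cross at equal angles $\pi/m$, or the complement of $D_*$ reaches the origin with density zero.
\item There is $m_0(\al)$ such that $0\notin\pa D_*$ if $m\ge m_0$. In that case $\Sigma$ is a finite set of right-angle crossings.
\end{enumerate}
\end{theorem}

\begin{rem}
It follows that the normalized area and angular velocity stay between positive constants on all of $\cC_m$, and that every branch loses convexity. The limit is a weak solution of gSQG, because the identity
\begin{align*}
\Omega\int_Dx^\perp\cdot\nabla\chi+\frac12\iint_{D\times D}\nabla^\perp K(x-y)\cdot(\nabla\chi(x)-\nabla\chi(y))=0,\qquad\chi\in C_c^\infty(\R^2),
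\end{align*}
is stable under this convergence.
\end{rem}

\begin{rem}
We have not been able to exclude the second alternative of (3) when $m<m_0$, and our $m_0$ is not explicit. We also do not prove that the limit is independent of the sequence.
\end{rem}

The proof is a blow-up analysis, and several of its tools are borrowed. Tracking the sign of $h$ along the branch is the nodal argument of \cite{HMW}. We use a monotonicity formula of Weiss type \cite{We} for the Caffarelli--Silvestre extension \cite{CS}. It appears for thin obstacle problems in \cite{ALP,AS}, and a version was applied to gSQG patches with $\al<1$ in \cite{BXX}. The regularity criterion follows the scheme of White \cite{Wh}. Lemma \ref{lem:jacobi} is modeled on estimates for nonlocal minimal surfaces \cite{CC,CSV}, and Lemma \ref{lem:chords} is an infinitesimal form of the continuous Steiner symmetrization used in \cite{GPSY}.

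These tools do not prevent the patch or its complement from becoming thin. Two further arguments do. At tips and valleys we use a Liouville-type argument in a half-plane (Section \ref{sec:tips}). At the other points of the axes we combine an energy estimate, which needs $\al\ge1$, with the convexity in $r^2$ of the potential of a symmetric family of circular arcs (Section \ref{sec:end}).

\section{Existence of the global branch}\label{sec:branch}

Define
\begin{align*}
K^o(x,y)=\sum_{g\in G}\det(g)K(x-gy),\qquad K_m(r,t,\theta)=\sum_{l=0}^{m-1}K(re^{i\theta}-te^{2\pi il/m}).
\end{align*}

\begin{lemma}\label{lem:kernel}
(a) $K^o>0$ in $S\times S$. If $Q$ is a compact subset of a convex open set $Q'\subset S$, then $K^o\ge c>0$ on $Q\times Q$, where $c$ depends only on $\al$ and on $(Q,Q')$ up to rigid motions. For $y\in S$, the inner normal derivative of $K^o(\cdot,y)$ is positive on $\pa S\setminus\{0\}$. Also $\pa_\theta K_m<0$ for $0<\theta<\pi/m$.

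(b) If $B_{2\rho}(p)\subset S$, then $K(x-y)-K^o(x,y)$ and each of its derivatives are bounded on $B_\rho(p)\times B_\rho(p)$, independently of $m$ and $p$.
\end{lemma}

\begin{proof}
Let $p_t$ be the heat kernel of the plane and $p_t^S$ the Dirichlet heat kernel of $S$. We have $K=c\int_0^\infty p_t\,t^{-\al/2}dt$, so the method of images gives $K^o=c\int_0^\infty p^S_t\,t^{-\al/2}dt$. Domain monotonicity and Hopf's lemma give the claims on $K^o$ in (a). The claim on $K_m$ then follows from $K^o(re^{i\theta},te^{i\theta'})=K_m(r,t,\theta-\theta')-K_m(r,t,\theta+\theta')$.

In (b), the maximum principle gives $0\le p_t-p_t^S\le C\min(\rho^{-2},t^{-1})$, which bounds $K-K^o$. The points $gp$ lie on a circle and are at least $4\rho$ apart, so at most $CR/\rho$ of them lie in $B_R(p)$ for $R\ge\rho$. Hence the derivatives can be summed term by term.
\end{proof}

Call a smooth function $f$ on $\pa D$ \emph{odd} if $f\circ g=\det(g)f$ for all $g\in G$. The function $h$ is odd. For odd $f$,
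\begin{align}\label{eq:touch}
\cL f(x)=\int_\Gamma K^o(x,y)f(y)\,d\sigma(y)\qquad\text{if }x\in\Gamma\text{ and }f(x)=0 .
\end{align}
We now prove Theorem \ref{thm:branch} in five steps.

\subsection{Step 1: the equation is semilinear}

Put $A=|\delta_tz|^2/t^2=\int_0^1\!\int_0^1\cos(\beta(s-at)-\beta(s-bt))\,da\,db$. Then $F=\Lambda\phi+N(\Omega,\phi)$, where
\begin{align*}
\Lambda\phi&=\int_{-\pi}^\pi\frac{\delta_t\phi}{|t|^\al}\,dt,\\
N&=\int_{-\pi}^\pi\Big[(A^{-\al/2}-1)\sin\delta_t\beta+(\sin\delta_t\beta-\delta_t\beta)+t\Big]\frac{dt}{|t|^\al}+\Omega\,z\cdot z'.
\end{align*}
We have $\|\delta_t\beta\|_{L^\infty}\le C|t|^{1/2}$ and $\|\delta_t\beta\|_{H^1}\le C$. Hence $\|A-1\|_{L^\infty}\le C|t|$ and $\|A-1\|_{H^1}\le C|t|^{1/2}$, and the bracket has $H^1$ norm at most $C|t|$. These bounds persist in a complex neighborhood of any point of $\cU$, where the bracket is holomorphic in $\phi$. Since $\al<2$, the map $N:\R\times\cU\to H_m$ is real analytic. It is bounded on sets where
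\begin{align}\label{eq:bounded}
|\Omega|+\|\phi\|_{H^1}+(\inf A)^{-1}\le C.
\end{align}
The operator $\Lambda$ has symbol $\lambda_k=\int_{-\pi}^\pi|t|^{-\al}(1-\cos kt)\,dt$. This is positive for $k\ne0$, and tends to infinity because $\al\ge1$. On $X_m$ the equation thus reads $\phi+\Lambda^{-1}N(\Omega,\phi)=0$, with $\Lambda^{-1}$ compact. In particular, the odd solutions that satisfy \eqref{eq:bounded} form a compact set.

\subsection{Step 2: analyticity}

We use the translation trick of \cite{An}. Fix a solution, let $P$ be the projection of $H_m$ on the frequencies $|k|\le M$, and let $Q=I-P$. Since $\|\Lambda^{-1}Q\|\to0$ as $M\to\infty$, the implicit function theorem applies to $Q\phi+\Lambda^{-1}QN=0$ for large $M$. All nearby solutions therefore satisfy $\phi=P\phi+\Xi(\Omega,P\phi)$ with $\Xi$ analytic.

The translates $\phi(\cdot+a)$ are solutions in $H_m$, and $P\phi(\cdot+a)$ is analytic in $a$. So $a\mapsto\phi(\cdot+a)\in H_m$ is analytic near $0$, and $\phi$ is real analytic. Differentiating at $a=0$ gives
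\begin{align}\label{eq:der}
\phi'=P\phi'+D\Xi(\Omega,P\phi)P\phi'.
\end{align}
Consequently $h\in C^1$ depends continuously on the solution. The solution set is also locally homeomorphic to a finite-dimensional real analytic set, so it is locally path-connected \cite{Lo}.

\subsection{Step 3: the linearization at the disk}

Let $k$ be a positive multiple of $m$ and $\phi=\ep(k-1/k)\sin ks$. To first order in $\ep$ we have $z=e^{is}(1+\ep\cos ks-i\ep k^{-1}\sin ks)$, so the normal displacement is $\ep\cos ks$. On the disk, $\cL\cos ks=(\Omega-\Omega_k)\cos ks$. Since $F=\pa_s\Psi(z(s))$, we get
\begin{align}\label{eq:lin}
\pa_\phi F(\Omega,0)\sin ks=\frac{k^2}{k^2-1}(\Omega_k-\Omega)\sin ks,\qquad \pa_\phi h(0)\sin ks=\frac{k^2}{k^2-1}\sin ks.
\end{align}
By the theorem of Crandall and Rabinowitz \cite{CR}, the nontrivial solutions near $(\Omega_m,0)$ form a curve with $\phi=\ep\sin ms+o(\ep)$. By \eqref{eq:der}, $h/\ep$ tends in $C^1$ to a positive multiple of $\sin ms$ along this curve.

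\subsection{Step 4: the sign of $h$}

Let $\phi\in\cU\cap X_m$. By symmetry and injectivity, $z(s)$ lies on an axis of $G$ only if $s\in\frac\pi m\Z$, and the origin lies inside the curve. Since $n=1$ at $s=0$, we have $z(0)>0$ and $z((0,\pi/m))=\pa D\cap S$.

Let $\cN^\pm$ be the set of solutions with $\pm h>0$ on $(0,\pi/m)$, $\pm h'(0)>0$ and $\pm h'(\pi/m)<0$. By Step 2 these sets are open in the solution set. The translation by $\pi/m$, which rotates the patch, exchanges them. By Step 3 they contain the two halves of the local curve.

We claim that a solution with $\phi\ne0$ and $h\ge0$ on $(0,\pi/m)$ belongs to $\cN^+$. We have $h\not\equiv0$, so \eqref{eq:h} and \eqref{eq:touch} exclude an interior zero. Suppose that $h'(0)=0$. Then $h=O(|s|^3)$, because $h$ is odd. In $\cL h(z(s))=0$, the arc $I_s=z((s/2,3s/2))$ and its images under $G$ contribute $O(s^{4-\al})$. The remaining terms that contain the factor $h(s)$ are $O(s^{4-\al}|\log s|)$. Thus
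\begin{align*}
\int_{\Gamma\setminus I_s}K^o(z(s),y)h(y)\,d\sigma=o(s).
\end{align*}
By Lemma \ref{lem:kernel}(a) the left side is at least $cs$, a contradiction. The endpoint $\pi/m$ is handled in the same way.

Next, suppose that solutions in $\cN^\pm$ converge to $(\Omega,0)$. By the compactness of $\Lambda^{-1}$, a subsequence of $\phi/\|\phi\|$ converges to a nonzero element of the kernel of $\pa_\phi F(\Omega,0)$. By \eqref{eq:lin}, $\Omega=\Omega_k$ for some $k$, and $\sin ks$ has one sign on $(0,\pi/m)$. Hence $k=m$.

\subsection{Step 5: conclusion}

By Step 4, the set $\cN^+\cup\cN^-\cup\{(\Omega_m,0)\}$ is open and closed in the closure of the nontrivial solutions. So it contains $\cC_m$. Rabinowitz's theorem (\cite{Ra}, see also \cite[Section II.3]{Ki}) states that if the Leray--Schauder index of the trivial solution of a compact perturbation of the identity changes at a parameter value, then the bifurcating component is not compact or contains another trivial solution. By \eqref{eq:lin} the index changes at $\Omega_m$, and we have just excluded the second option. Path-connectedness follows from Steps 2 and 3. This proves Theorem \ref{thm:branch}. \qed

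\section{Regularity of solutions}\label{sec:reg}

In this section and the next, all V-states are monotone and normalized, their angular velocities are bounded by a fixed constant, and $m$ is allowed to vary. We have $\Omega>0$ by the theorem of \cite{GPSY} quoted in the introduction. Evaluating \eqref{eq:V} at $P_\pm$ gives
\begin{align}\label{eq:Om}
\Omega(1-r_-^2)\le4\pi/\ga.
\end{align}
In $S$ we have, in the sense of distributions,
\begin{align}\label{eq:ang}
-\pa_\theta\Psi(x)=\int_\Gamma K^o(x,y)h(y)\,d\sigma(y)>0.
\end{align}
This gives the \emph{sign property}: in the annulus $r_-\le|x|\le1$, the function $\Psi$ is positive in $D$ and negative outside $\overline D$.

\subsection{Rescalings}

For $x,y\in\R^2$ and $\zeta\ge0$ put
\begin{align*}
k(x,\zeta;y)=(|x-y|^2+\zeta^2)^{-\al/2}-K(y)+\one_{|y|>1}\,x\cdot\nabla K(y).
\end{align*}
This is a continuous function of $(x,\zeta)$ with values in $L^1(dy)$, and $\int k\,dy=-\frac{2\pi}\ga\zeta^\ga$. A \emph{pair} $(u,V)$ consists of a function $0\le u\le1$ and the trace $V=U(\cdot,0)$ of
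\begin{align}\label{eq:pair}
U(x,\zeta)=V(0)+b\cdot x+\int k(x,\zeta;y)u(y)\,dy+\frac\omega2\Big(|x|^2-\frac2\al\zeta^2\Big),
\end{align}
where $b\in\R^2$ and $\omega\in\R$. Direct computation gives
\begin{align}\label{eq:ext}
\dv(\zeta^{\al-1}\nabla U)=0\ \text{ for }\zeta>0,\qquad -\zeta^{\al-1}\pa_\zeta U\to2\pi u\ \text{ as }\zeta\to0.
\end{align}
The rescaling $(u(p+\rho\,\cdot),\rho^{-\ga}V(p+\rho\,\cdot))$ is again a pair, with $\omega$ replaced by $\rho^\al\omega$. We denote its linear coefficient by $b(p,\rho)$. For the pair $(\one_D,\Psi)$ we have $\omega=\Omega$ and
\begin{align}\label{eq:b}
b(p,\rho)=\Omega\rho^{\al-1}p-\int_{|y|>1}\one_D(p+\rho y)\nabla K(y)\,dy.
\end{align}
If $\al>1$, this is bounded for $\rho\le1$ and bounded $p$. If $\al=1$ it may be large, and every pair satisfies
\begin{align}\label{eq:blog}
b(p,\rho')-b(p,\rho)=\int_{\rho'<|y|<\rho}u(p+y)\frac{y}{|y|^3}\,dy\qquad(\rho'<\rho).
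\end{align}

Consider rescalings $(u_j,V_j)$ of V-states with $p_j$ bounded, and with either $\rho_j\to0$ or $(p_j,\rho_j)=(0,1)$. If $V_j(0)$ and $b_j$ are bounded, then along a subsequence $u_j\rightharpoonup u$ weakly-$*$ and $U_j\to U$ locally uniformly. We call $(u,V)$ a \emph{limit pair}. The sign property passes to the limit: inside the limit of the rescaled annuli, $u=1$ a.e.\ on $\{V>0\}$ and $u=0$ a.e.\ on $\{V<0\}$. If $\rho_j\to0$, then $\omega=0$, and if in addition $\al>1$, then
\begin{align}\label{eq:rep}
V(x)-V(0)=\int[K(x-y)-K(y)]u(y)\,dy.
\end{align}
A \emph{blow-up} of a limit pair is a limit of its rescalings at a fixed point as $\rho\to0$. When $\rho_j\to0$ we also consider \emph{blow-downs}, for which $\rho\to\infty$. By a diagonal argument, both are again limit pairs.

\subsection{The monotonicity formula}

Let $B_1^+=\{X=(x,\zeta):|X|<1,\ \zeta>0\}$, with spherical boundary $\pa^+B_1$. Define
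\begin{align*}
W(0,1)=\int_{B_1^+}\zeta^{\al-1}|\nabla U|^2-4\pi\int_{B_1}uV-\ga\int_{\pa^+B_1}\zeta^{\al-1}U^2,
\end{align*}
and let $W(p,\rho)$ be the same quantity for the rescaled pair. The energy inequality for \eqref{eq:ext}, applied to $U_j-U$, shows that $W$ is continuous under the above convergence.

Two consequences of integration by parts will be used. First, $W$ is unchanged when $(u,V)$ is replaced by the \emph{complementary pair} $(1-u,-V)$, whose extension is $-U-\frac{2\pi}\ga\zeta^\ga$. Second, if $\al=1$, then adding $b\cdot x$ to $U$ changes $W(0,1)$ by $-4\pi b\cdot\int_{B_1}ux$. Hence
\begin{align}\label{eq:Wb}
W(p,\rho)=-4\pi\,b(p,\rho)\cdot\int_{B_1}u(p+\rho x)\,x\,dx+O(1)\qquad\text{if }\al=1\text{ and }V(p)=0.
\end{align}

\begin{lemma}\label{lem:weiss}
For V-states and for limit pairs, with $X$ measured from $(p,0)$,
\begin{align*}
W(p,\rho_2)-W(p,\rho_1)=2\int_{\rho_1<|X|<\rho_2,\ \zeta>0}\zeta^{\al-1}\frac{(X\cdot\nabla U-\ga U)^2}{|X|^{4+\ga}}\,dX.
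\end{align*}
\end{lemma}

\begin{proof}
It suffices to consider a V-state. We translate $p$ to $0$. Put $\mathcal E=\int_{B_\rho^+}\zeta^{\al-1}|\nabla U|^2$ and $\mathcal P=\int_{B_\rho}\one_D\Psi$. Write $\langle f\rangle=\int_{\pa^+B_\rho}\zeta^{\al-1}f$, and let $U_\nu$ be the radial derivative. We integrate
\begin{align*}
\dv\big(\zeta^{\al-1}(|\nabla U|^2X-2(X\cdot\nabla U)\nabla U)\big)=\al\zeta^{\al-1}|\nabla U|^2
\end{align*}
over $B_\rho^+\cap\{\zeta>\delta\}$ and let $\delta\to0$. The limit is justified because, locally, $\zeta^{\al-1}\pa_\zeta U$ is bounded, $|\nabla_xU|\le C\zeta^{1-\al}\log(2+1/\zeta)$, and $\nabla_xU(\cdot,\zeta)\to\nabla\Psi$ in $L^1$. Since $\Psi=0$ on $\pa D$, we have $\one_D\nabla\Psi=\nabla(\one_D\Psi)$. We obtain
\begin{align*}
\al\mathcal E=\rho\mathcal E'-2\rho\langle U_\nu^2\rangle-4\pi(\rho\mathcal P'-2\mathcal P).
\end{align*}
Also $\mathcal E=2\pi\mathcal P+\langle UU_\nu\rangle$. Differentiating $W=\rho^{-2-\ga}(\mathcal E-4\pi\mathcal P)-\ga\rho^{-3-\ga}\langle U^2\rangle$ and using both identities gives $W'=2\rho^{-2-\ga}\langle(U_\nu-\ga U/\rho)^2\rangle$.
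\end{proof}

Suppose that $V(p)=0$ and that $b(p,\rho)$ is bounded as $\rho\to0$. Then $W(p,0+)$ is finite and blow-ups exist. By the lemma, each of them is a \emph{cone}: $U$ is homogeneous of degree $\ga$, and so $u$ is homogeneous of degree $0$. The same holds for blow-downs if $b$ is bounded as $\rho\to\infty$. For a cone,
\begin{align}\label{eq:Wcone}
W=-2\pi\int_{B_1}uV.
\end{align}

\begin{lemma}\label{lem:cones}
Let $(u,V)$ be a cone.
\begin{enumerate}
\item[(a)] If $\al=1$, then $\int_{B_1}ux\,dx=0$.
\item[(b)] Let $u=\lambda_\pm$ on $\{\pm x_1>0\}$. If $\al>1$, then $V=c(\lambda_+-\lambda_-)\operatorname{sgn}(x_1)|x_1|^\ga$ with $c>0$. If $\al=1$, then $u$ is constant and $V$ is linear.
\item[(c)] Let $u$ be the indicator function of $l\ge1$ equally spaced sectors of the same opening in $(0,2\pi/l)$, and let $V$ vanish on their sides. Then the opening is $\pi/l$, and $l\ge2$ if $\al=1$.
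\item[(d)] Let $u$ be the indicator function of $\{|\theta|<a\}\cup\{|\theta-\pi|<a'\}$, with $a,a'\in[0,\pi/2)$ not both zero. If $V$ vanishes on the rays $\theta=\pm a$ and $\theta=\pi\pm a'$, then $a=a'=\pi/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a cone, $b(0,\rho)$ is constant, so \eqref{eq:blog} gives (a). Part (b) follows from \eqref{eq:rep} if $\al>1$, and from (a) and \eqref{eq:pair} if $\al=1$.

The function $\cG_l(\theta)=\int_0^\infty[K_l(1,t,\theta)-lt^{-\al}]\,t\,dt$ is defined unless $l=\al=1$, a case that (a) excludes. It is integrable, even and $2\pi/l$-periodic. It has mean zero because $\int k(x,0;y)\,dy=0$. It is strictly decreasing on $(0,\pi/l)$, obviously if $l=1$ and by Lemma \ref{lem:kernel} otherwise. If the opening in (c) is $\vartheta$, averaging $V$ over $l$ corresponding sides removes the linear terms and gives $\int_0^\vartheta\cG_l=0$. Hence $\vartheta=\pi/l$.

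In (d) it suffices to show that $a=a'$. For $\al=1$ this follows from (a). For $\al>1$, suppose that $d=a-a'>0$. Then
\begin{align*}
0=V(e^{ia})-V(e^{i(\pi-a')})=\int_{a+a'-d}^{a+a'+d}\cG_1-\int_{\pi-d}^{\pi+d}\cG_1.
\end{align*}
The right side is positive, because $\cG_1$ is a strictly increasing function of $|\theta-\pi|$ on $(0,2\pi)$. This is a contradiction.
\end{proof}

If $\al>1$, let $W_0<0$ be the value of \eqref{eq:Wcone} for a half-plane. If $\al=1$, put $W_0=-\infty$. We record two facts about a point $p$ with $V(p)=0$.
\begin{enumerate}
\item[(F1)] If $u(p+\rho\,\cdot)$ tends to the indicator function of a half-plane as $\rho\to0$, then $W(p,0+)=W_0$. For $\al=1$ this follows from \eqref{eq:blog} and \eqref{eq:Wb}.
\item[(F2)] Suppose that, near $p$, $V$ vanishes on one side of a smooth curve through $p$ and $u$ vanishes on the other side. Then $W(p,0+)=0$. Indeed, the vanishing of $V$ bounds $b(p,\rho)$, and $uV=0$ for every blow-up.
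\end{enumerate}

\subsection{A criterion for regularity}

For $p\in\pa D$, let $\cR(p)$ be the supremum of the radii $\rho$ such that $\pa D\cap B_\rho(p)$ is connected and has curvature $|\kappa|\le1/(4\rho)$. Such an arc is nearly straight, so all smaller radii have the same property.

\begin{prop}\label{prop:eps}
There are $w_*\in(W_0,0)$ and $c>0$ such that, if $p\in\pa D$, $\rho\le1$ and $W(q,\rho)\le w_*$ for all $q\in\pa D\cap B_\rho(p)$, then $\cR(p)\ge c\rho$.
\end{prop}

\begin{proof}
If not, there are $D_j,p_j,\rho_j$ that satisfy the hypothesis with thresholds decreasing to $W_0$, while $\rho_j/\cR(p_j)\to\infty$. Choose $q_j\in\pa D_j\cap B_{\rho_j}(p_j)$ at which $(\rho_j-|q-p_j|)/\cR(q)$ is at least half of its supremum. Rescale at $q_j$ by $\cR(q_j)$. Then $\cR(0)=1$, and $\cR\ge1/4$ on balls that exhaust the plane. Along a subsequence, the boundaries converge in $C^1_{loc}$, with multiplicity one and with $|\kappa|\le1$, to the boundary of a $C^{1,1}$ set.

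This set is a half-plane. If $\al>1$, then $W(0,\cdot)\le W_0$ in the limit, while $W(0,0+)=W_0$ by (F1). So the limit is a $C^1$ cone. If $\al=1$, then \eqref{eq:Wb} gives $|b_j|\to\infty$. Since $V_j=b_j\cdot x+O(1)$ locally, the limit boundary is the line orthogonal to $e=\lim b_j/|b_j|$. By \eqref{eq:Wb} again, $e$ is its inner normal.

It remains to show that $\kappa\to0$ locally uniformly, since this contradicts $\cR(0)=1$. Split $K=K^\flat+K^\sharp$ with a smooth radial cutoff, so that both parts are nonnegative, $K^\flat$ is supported in $B_2$, and $K^\sharp$ vanishes on $B_1$. Equation \eqref{eq:F} becomes
\begin{align}\label{eq:split}
\int K^\flat(\delta_tz)\sin(\delta_t\beta)\,dt+Y(z)\cdot z'=0,
\end{align}
where $Y$ is the gradient of $K^\sharp*u_j$ plus the gradient of the rescaled rotation term. Put $a=-Y\cdot n$. Then $a\ge c>0$ on each bounded arc for large $j$. Indeed, $a\to\int_\R K^\sharp(t,0)\,dt$ if $\al>1$, and $Y=b_j+O(1)$ if $\al=1$.

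Differentiate \eqref{eq:split} in $s$. We have $|\pa_sK^\flat(\delta_tz)|\le C|t|^{-\al}$ and $|\delta_t\beta|\le\min(|t|,o(1))$. Also $z'\cdot\nabla Y\,z'\to0$, because $\nabla^2K^\sharp\in L^1$ and a half-plane is invariant under tangential translations. Therefore, uniformly for bounded $s$,
\begin{align*}
\int_{|t|\le3}K^\flat(\delta_tz)\cos(\delta_t\beta)\,\delta_t\kappa\,dt+a\kappa=o(1).
\end{align*}
Fix a small $\ep$, and maximize $\kappa(s)-\ep s^2$ over $|s|\le2\ep^{-1/2}$. At the maximum point, $\ep s^2\le2$ and $\delta_t\kappa\ge-C\sqrt\ep\,|t|$ for $|t|\le3$. So $\kappa\le C\sqrt\ep+o(1)$ at that point, and hence also on $|s|\le3$. The same argument applies to $-\kappa$.
\end{proof}

Call a point $p$ of a limit pair \emph{regular} if $W(p,0+)<w_*$. By the continuity and monotonicity of $W$, the proposition gives $\cR\ge c$ on the approximating boundaries near a regular point.

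\begin{lemma}\label{lem:high}
If $\cR(p)\ge c$, then all derivatives of $\beta$ are bounded on $\pa D\cap B_{c/4}(p)$, by constants that do not depend on the V-state.
\end{lemma}

\begin{proof}
Let $k\ge2$. Assume that $\beta',\dots,\beta^{(k-1)}$ are bounded on a subarc of $\pa D\cap B_{c/2}(p)$, and let $d(s)$ be the distance to its endpoints. Put $f=\beta^{(k)}$, and let $s$ maximize $d^k|f|$. We may assume that $f(s)=M>0$, the other sign being symmetric.

Use \eqref{eq:split} with the cutoff at scale $\delta=\ep d(s)$, for a small fixed $\ep$. Writing the part of $Y$ that comes from distances less than a small multiple of $c$ as a boundary integral, we get $a\ge c'\int_{3\delta}^{c'}t^{-\al}dt-C\ge c''\delta^{1-\al}$. Moreover $|Y|\le C\delta^{-\al}$, and $|\nabla^lY|\le C\delta^{1-\al-l}$ for $l\ge1$.

Differentiate $k$ times. Apart from the leading one, each integrand is bounded by $C(1+M)|t|^{1-\al}$. Hence
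\begin{align*}
\int K^\flat(\delta_tz)\cos(\delta_t\beta)\,\delta_tf\,dt+aM\le C\delta^{2-\al}M+C\delta^{1-\al-k}.
\end{align*}
By the choice of $s$ we have $\delta_tf\ge-CM|t|/d(s)$, so the integral is at least $-C\ep\delta^{1-\al}M$. For small $\ep$ we conclude that $M\le C\delta^{-k}$. So $d^k|f|$ is bounded, and we continue by induction on slightly smaller arcs.
\end{proof}

\subsection{Estimates inside the sector}

Let $(u,V)$ be a limit pair, and let $\Gamma_j$ be the rescaled arcs. Along a subsequence, the rescaled sectors converge to a convex set with interior $S_\infty$. The rescaled rotation fields $Z_j=(p_j+\rho_jx)^\perp/\max(|p_j|,\rho_j)$ converge to a field $Z$. Put $h_j=Z_j\cdot n$.

\begin{lemma}\label{lem:jacobi}
(a) If $Z\cdot\nabla u\not\equiv0$ in $S_\infty$, then $V$ is strictly decreasing along the orbits of $Z$ in $S_\infty$. For each compact $Q\subset S_\infty$ we have $h_j\ge c_Q>0$ on $\Gamma_j\cap Q$ for large $j$.

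(b) If $\rho_j\to0$, $u$ is constant and $V=0$, then each compact subset of $S_\infty$ is disjoint from $\Gamma_j$ for large $j$.
\end{lemma}

\begin{proof}
Let $B$ be a ball with $2B\Subset S_\infty$, and take $0\le\eta\in C_c^\infty(B)$ with $\eta=1$ on $\frac12B$. Suppose that $\Gamma_j$ meets $\{\eta>0\}$. Let $\ep_j>0$ be the minimum of $h_j/\eta$ there, attained at $x_j$. Put $X=\eta\,n(x_j)$ and $\tilde X=\sum_g\det(g)\,g_*X$. The odd function $f_j=h_j-\ep_j\tilde X\cdot n$ vanishes at $x_j$, and
\begin{align*}
f_j\ge\ep_j\eta\,(1-n(x_j)\cdot n)\ge0\quad\text{on }\Gamma_j.
\end{align*}
By \eqref{eq:h}, \eqref{eq:touch}, \eqref{eq:J} and \eqref{eq:b},
\begin{align}\label{eq:key}
\frac1{\ep_j}\int_{\Gamma_j}K^o(x_j,y)f_j\,d\sigma=-\cJ[\tilde X](x_j)=-\int u_jT_j\,dy-(b_j+\omega_jx_j)\cdot X(x_j),
\end{align}
where
\begin{align*}
T_j(y)=\dv_y\big[K^o(x_j,y)X(y)-K(x_j-y)X(x_j)\big]+\one_{|y|>1}X(x_j)\cdot\nabla K(y).
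\end{align*}
By Lemma \ref{lem:kernel}(b), $T_j$ is $O(|y-x_j|^{-\al})$ locally and $O(|y|^{-\al-2})$ at infinity, and the sequence $T_j$ is precompact in $L^1$. The divergence theorem gives $\int_{\R^2}T_j=0$. In particular, \eqref{eq:key} is bounded.

In case (a), there is $0\le\chi\in C_c^\infty(S_\infty)$ such that $\int\chi h_j\,d\sigma=\int u_jZ_j\cdot\nabla\chi$ has a positive limit. Lemma \ref{lem:kernel}(a) gives $K^o(x,y)\ge c\chi(y)$ for $x\in B$. Hence $Z\cdot\nabla V\le-c$ in $B$, by \eqref{eq:ang}. Since $\int\chi X\cdot n\,d\sigma=\int u_j\dv(\chi X)$ is bounded, \eqref{eq:key} gives $C\ep_j\ge\int\chi f_j\,d\sigma\ge c-C\ep_j$. So $\ep_j$ is bounded below.

In case (b) we have $b_j\to0$ and $\omega_j\to0$, so \eqref{eq:key} tends to zero. Thus $\int\eta(1-n(x_j)\cdot n)\,d\sigma\to0$. Also $\int\eta\,n\,d\sigma=\int u_j\nabla\eta\to0$. So the length of $\Gamma_j\cap\frac12B$ tends to zero. The arc $\Gamma_j$ is connected and ends outside $B$, and therefore it misses $\frac14B$ for large $j$.
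\end{proof}

In case (a), on each orbit in the annulus, $V_j$ changes sign exactly on $\Gamma_j$. Hence in the limit annulus $u=\one_{\{V>0\}}$, and $\Gamma_j$ converges to the graph of a continuous function of the orbit. This graph is the zero set of $V$. It may touch $\pa S_\infty$ or go to infinity, and it is locally Lipschitz inside $S_\infty$.

\section{Tips and valleys}\label{sec:tips}

Fix $w_1\in(W_0,w_*)$. The purpose of this section is to prove the following estimate.

\begin{prop}\label{prop:tips}
For each $d>0$ there is $c>0$, independent of $m$, with the following property. If $r_-\le1-d$, then $W(P_+,c)\le w_1$. If in addition $r_-\ge d$, then $W(P_-,c)\le w_1$.
\end{prop}

A \emph{chord} of an open set $E$ is a connected component of its intersection with a horizontal line. The \emph{center} of a chord is the first coordinate of its midpoint, or $-\infty$ if the chord is unbounded to the left.

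\begin{lemma}\label{lem:chords}
Let $E\subset\{x_1<C\}$ be open. Let $V$ be continuous and vanish on $\pa E$, and suppose that
\begin{align*}
V(x-\tau e_1)-V(x+\tau e_1)=\int_E[K(x-\tau e_1-y)-K(x+\tau e_1-y)]\,dy
\end{align*}
with absolute convergence. Assume that either $E\cap\{x_1>-M\}$ is bounded for every $M$, or $E$ is periodic in $x_2$. Assume also that for every $M$, the number of chords contained in $\{x_1>-M,\ x_2=t\}$ is locally integrable in $t$ outside a locally finite set. Then there is no $\lambda$ for which the union $E^+$ of the chords with center greater than $\lambda$ and the set $E^-=E\setminus E^+$ both have positive measure.
\end{lemma}

\begin{proof}
Suppose that such a $\lambda$ exists. The set $E^+$ lies in a vertical strip. Let $E''_\delta$ be its part within distance $\delta$ of the exceptional heights, and let $E'_\delta=E^+\setminus E''_\delta$. Define
\begin{align*}
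T_\tau(A,B)=\frac1\tau\int_A\int_B[K(x-\tau e_1-y)-K(x+\tau e_1-y)]\,dy\,dx,
\end{align*}
where $A$ is restricted to one period in the periodic case.

Since $V$ vanishes at both ends of each chord, the integral of $V(x-\tau e_1)-V(x+\tau e_1)$ over a chord of $E'_\delta$ is $o(\tau)$, uniformly. Hence $T_\tau(E'_\delta,E)\to0$ as $\tau\to0$. By antisymmetry, $T_\tau(E'_\delta,E'_\delta)=0$. Next,
\begin{align*}
|T_\tau(E'_\delta,E''_\delta)|\le C\iint\min(|t-t'|^{-\al},|t-t'|^{-\al-1})\,dt\,dt',
\end{align*}
where $t$ and $t'$ run over the heights of the two sets. This tends to zero with $\delta$, because $\al<2$.

Finally, take a chord of $E^+$ and a chord of $E^-$ at different heights. Their interaction $\iint K$ is an even, strictly decreasing function of the difference of the centers, with nonzero derivative when the centers differ. If the second chord is a half-line, the interaction has negative derivative as the first one moves to the right. So each such pair contributes a nonnegative amount to $T_\tau$, with a positive limit as $\tau\to0$. By Fatou's lemma, $\liminf_{\tau\to0}T_\tau(E'_\delta,E^-)\ge c>0$, uniformly for small $\delta$. This contradicts the previous paragraph.
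\end{proof}

We turn to the proof of Proposition \ref{prop:tips}. By \eqref{eq:Om}, $\Omega$ is bounded. Suppose that the proposition fails. By (F1), there are then V-states and radii $\rho_j\to0$ with $W(P,\rho_j)=w_1$, where $P$ is $P_+$ or $P_-$.

\subsection{Step 1: a limit in a half-plane}

Rescale at $P$ by $\rho_j$. If $P=P_-$, pass to the complementary pair and let the $x_1$-axis point toward the center. In both cases $V_j(0)=0$, $V_j\ge0$ on a longer and longer part of the negative $x_1$-axis, and $u_j\to0$ in $\{x_1>0\}$.

The vectors $b_j$ are bounded. This needs proof only for $\al=1$. By symmetry $b_j=b_{j,1}e_1$, and $V_j(-e_1)\ge0$ bounds $b_{j,1}$ from above. If $b_{j,1}\to-\infty$, the sign property gives $u_j\to\one_{\{x_1<0\}}$. Then $W\to-\infty$ by \eqref{eq:Wb}, which is false.

We obtain a limit $(u,V)$ with $W(0,1)=w_1$ and
\begin{align*}
u=0\text{ in }\{x_1>0\},\qquad V(0)=0,\qquad V(x_1,0)\ge0\text{ for }x_1<0,\qquad V(0,x_2)\le0.
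\end{align*}
The sign property holds in $\{x_1<0\}$. The pair is even in $x_2$. It is also $L$-periodic in $x_2$, where $L=\lim2\pi|P|/(m_j\rho_j)\in[0,\infty]$. Here $L=0$ means independence of $x_2$, and $L=\infty$ means no condition.

\subsection{Step 2: every blow-down is $(0,0)$}

Let $\al>1$. A blow-down $(u_\infty,V_\infty)$ is a cone with $W\ge w_1>W_0$. Suppose that $u_\infty$ depends on $x_2$. Then $L=\infty$, and by Lemma \ref{lem:jacobi}(a), $V_\infty$ is strictly decreasing in $|x_2|$. So $u_\infty$ is the indicator function of a sector of opening less than $\pi$, on whose sides $V_\infty$ vanishes. This contradicts Lemma \ref{lem:cones}(c). Therefore $u_\infty=\lambda\one_{\{x_1<0\}}$. If $\lambda>0$, then Lemma \ref{lem:cones}(b) and the sign property give $\lambda=1$, and so $W=W_0$. Hence $\lambda=0$.

Let $\al=1$. By \eqref{eq:blog}, $b_1(0,R)$ increases with $R$. It is bounded above because $V\ge0$ on the negative axis. Hence it has a limit $b_\infty$, and
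\begin{align}\label{eq:abs}
\int_{|y|>1}u(y)\frac{|y_1|}{|y|^3}\,dy<\infty.
\end{align}
So $u_\infty=0$ and $V_\infty=b_\infty x_1$. We have $b_\infty\le0$ by the sign on the axis, and $b_\infty\ge0$ by the sign property.

It follows that \eqref{eq:rep} also holds for $\al=1$, as a limit of integrals over $B_R$. By \eqref{eq:abs}, the integrals for horizontal differences of $V$ converge absolutely.

\subsection{Step 3: the shape of the limit}

If $L=\infty$, then for every $\ep>0$ there is $R$ such that
\begin{align}\label{eq:thin}
u=0\quad\text{a.e. in }\{|x|>R,\ |x_2|>\ep|x|\}.
\end{align}
Otherwise, take points of the support of $u$ that tend to infinity in this region, and rescale by their moduli. By Step 2, a diagonal sequence converges to $(0,0)$, and its boundaries accumulate at a point off the axis. This contradicts Lemma \ref{lem:jacobi}(b).

We claim that $u$ depends on $x_2$. If it does not, then $\pa_2V$ is constant by \eqref{eq:pair}, and hence zero by evenness. If $L=\infty$, then \eqref{eq:thin} gives $u=0$, so $V=0$ and $W=0$. If $L<\infty$, then each vertical line in $\{x_1<0\}$ contains a zero of $V$, because each circle in the annulus meets $\Gamma$. So $V=0$ in $\{x_1<0\}$, and $W(0,0+)=0$ by (F2). Both cases contradict $W(0,1)=w_1<0$.

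Thus $L>0$, and Lemma \ref{lem:jacobi}(a) applies. We get $u=\one_E$, where
\begin{align*}
E=\{x_1<0,\ V>0\}=\{(-t,x_2):t>0,\ \dist(x_2,L\Z)<w(t)\}
\end{align*}
and $L\Z=\{0\}$ if $L=\infty$. The function $w\not\equiv0$ is continuous, $w(0)=0$, and $V(-t,w(t))=0$. It is locally Lipschitz where $0<w<L/2$. If $L=\infty$, then by \eqref{eq:thin} it is finite and $w(t)=o(t)$ as $t\to\infty$.

\subsection{Step 4: $w$ is nondecreasing}

The set $E$ is unbounded to the left. Otherwise $V(-t,0)$ would vanish for all large $t$, whereas by \eqref{eq:rep} it would be strictly decreasing there. Hence for each $\lambda$, the chords with center at most $\lambda$ fill a set of positive measure.

Suppose that $w(t_1)>w(t_2)$ with $t_1<t_2$. The chords through the points $(-t_1,x_2)$ with $w(t_2)<x_2<w(t_1)$ have center greater than $-t_2$. This contradicts Lemma \ref{lem:chords}, whose counting hypothesis holds away from the heights in $\frac L2\Z$ by the area formula.

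\subsection{Step 5: contradiction}

If $L<\infty$, Step 4 shows that $E$ has positive density at infinity, against Step 2. So $L=\infty$.

Fix $\sigma\in(1/2,1)$ with $(1+\sigma)^\ga-(1-\sigma)^\ga>1$. Since $w(t)/t\to0$, there are arbitrarily large $a$ with $w(\sigma a)\ge\sigma w(a)>0$. For such $a$ put $H=w(a)$ and $x=(-a,H)$. If $a$ is large, then $|x-y|<|y|$ for all $y\in E$ with $y_1\le-\sigma a$. Moreover
\begin{align*}
E\supset Q:=\{|y_1+a|<(1-\sigma)a,\ |y_2|<\sigma H\},
\end{align*}
and both $Q$ and $E\cap\{y_1>-\sigma a\}$ lie in $Q'=(-2a,0)\times(-H,H)$. Hence
\begin{align*}
0=V(x)\ge\int_QK(x-y)\,dy-\int_{Q'}K(y)\,dy.
\end{align*}
With $\ell=a/H$, this reads
\begin{align*}
\int_{1-\sigma}^{1+\sigma}\int_{|y_1|<(1-\sigma)\ell}K(y)\,dy_1dy_2\le\int_0^1\int_{|y_1|<2\ell}K(y)\,dy_1dy_2.
\end{align*}
As $\ell\to\infty$, the quotient of the two sides tends to $(1+\sigma)^\ga-(1-\sigma)^\ga>1$. This includes the case $\al=1$, where the two sides behave like $4\sigma\log\ell$ and $2\log\ell$. The contradiction proves Proposition \ref{prop:tips}. \qed

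\section{The end of the branch}\label{sec:end}

We begin with an inequality for the potential of $m$ equal circular arcs. Put $\cD=\pa_r^2-r^{-1}\pa_r$, so that $\cD r^2=0$.

\begin{lemma}\label{lem:convex}
Let $t>0$, $0<\Theta\le\pi/m$ and $g(r)=\int_0^\Theta K_m(r,t,\theta)\,d\theta$. Then $\cD g>0$ for all $r>0$ with $r\ne t$.
\end{lemma}

\begin{proof}
We may take $t=1$. For $r>1$, write $\cD K_m=\Delta K_m-2r^{-1}\pa_rK_m-r^{-2}\pa_\theta^2K_m$. The first two terms are positive. The third integrates to $-r^{-2}\pa_\theta K_m(r,1,\Theta)\ge0$.

Let $r<1$, and put $\tau=r^2$, $a=\al/2$, $\nu=m/2$ and $\vartheta=m\Theta$. We must show that $\pa_\tau^2g>0$. The Taylor coefficients of $(1-x)^{-a}$ are the moments of the probability measure $d\pi_a=\pi^{-1}\sin(\pi a)\,v^{a-1}(1-v)^{-a}dv$ on $(0,1)$. Hence the $k$-th Fourier coefficient of $|1-re^{i\theta}|^{-\al}$ is $\int(vr)^{|k|}(1-v\tau)^{-a}d\pi_a$. Summing over the multiples of $m$, we get
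\begin{align*}
g=\int_0^1(1-v\tau)^{-a}B(q)\,d\pi_a(v),\qquad q=(v^2\tau)^\nu,\qquad B(q)=\vartheta+2\sum_{l\ge1}\frac{q^l\sin l\vartheta}{l}.
\end{align*}
We show that the integrand has positive second derivative in $\tau$. This is clear for $\vartheta=\pi$. Otherwise, with $c=\cos\vartheta$,
\begin{align*}
B'=\frac{2\sin\vartheta}{1-2cq+q^2}>0,\qquad B\ge\vartheta,\qquad T:=-\frac{B''}{B'}=\frac{2(q-c)}{1-2cq+q^2}.
\end{align*}
The function $T$ is decreasing in $c$, so $qT\le2q/(1+q)\le1$. Put $\xi=v\tau/(1-v\tau)$ and $y=v^2\tau$. Then $\xi\ge y/(1-y)$, and this is at least $q/(1-q)$ and at least $\nu y^\nu=\nu q$. Using $a\ge1/2$ and $\nu\ge1$, we find
\begin{align*}
\tau^2(1-v\tau)^a\,\pa_\tau^2\big[(1-v\tau)^{-a}B\big]&=a(a+1)\xi^2B+\nu qB'\,(2a\xi+\nu-1-\nu qT)\\
&\ge\nu qB'\Big(\xi\Big(1+\frac{3B}{4B'}\Big)-qT\Big).
\end{align*}
Since $q\le(1-q)\xi$, it suffices to prove that $(1-q)T<1+3B/(4B')$.

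For $c\le-1/2$ we have $(1-q)(q+|c|)\le|c|+2qc^2$, and so $(1-q)T\le2|c|$. By monotonicity in $c$, it follows that $(1-q)T\le1$ for $c\ge-1/2$, which settles that case. If $c<-1/2$, then $\vartheta>2\pi/3$ and
\begin{align*}
1+\frac{3B}{4B'}\ge1+\frac{3\vartheta}{8\sin\vartheta}\ge1+\frac{\pi}{4\sin\vartheta}\ge1+\frac\pi2|c|>2|c|.
\end{align*}
This completes the proof.
\end{proof}

We now prove Theorem \ref{thm:end} in five steps. Let $D_j$ be as in its statement, with angular velocities $\Omega^j$. We pass to subsequences freely, and denote by $r_-$ the limit of the inner radii.

\subsection{Step 1: the angular velocity is bounded}

If $r_-<1$, this follows from \eqref{eq:Om}. Let $r_-=1$, so that $D_j\to B_1$, and suppose that $\Omega^j\to\infty$. Take $0\le\eta\in C_c^\infty(S)$ with $\eta(e^{i\pi/(2m)})>0$. Put $X=\eta(x)x$, and define $\tilde X$ as in Lemma \ref{lem:jacobi}. Since $\int_{\Gamma_j}X\cdot n\,d\sigma=\int_{D_j}\dv X\to\int_{\pa B_1}\eta>0$, the quotient $X\cdot n/h$ has a positive maximum $M_j$ on $\Gamma_j$, at some point $x_j$. Applying \eqref{eq:touch} to $M_jh-\tilde X\cdot n$ gives $\cJ[\tilde X](x_j)\le0$.

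Let $x_j\to x_*$. The area integral in \eqref{eq:J} converges to the corresponding integral for $B_1$ at $x_*$. The other term is $\Omega^j\eta(x_j)|x_j|^2\ge0$. So $\eta(x_*)=0$, and the integral for $B_1$ is nonpositive. But that integral equals $\int_{\pa B_1\cap S}K^o(x_*,y)\eta(y)\,d\sigma>0$, a contradiction.

\subsection{Step 2: the limit}

Let $(u,\Psi_*)$ be the limit of the pairs $(\one_{D_j},\Psi_j)$, and let $\Omega_*=\lim\Omega^j\ge0$.

\emph{Some limit point of the boundaries is not regular.} Otherwise $\cR\ge c$ on all of $\pa D_j$. This bounds the length, the curvature and the arc-chord constant, and the length is at least $2$. After dilating to length $2\pi$ we would have \eqref{eq:bounded}, and the sequence would stay in a compact subset of $\cC_m$.

In particular $r_-<1$, because for the disk all boundary points are regular by (F1). By Proposition \ref{prop:tips}, the tips are regular, and so are the valleys if $r_->0$.

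The function $u$ is not radial. If it were, $\Psi_*$ would be radial, and would vanish on the annulus $\mathcal A=\{r_-\le|x|\le1\}$. Then (F2) would give $W(P_+,0+)=0$, whereas $W(P_+,0+)\le w_1<0$.

Lemma \ref{lem:jacobi}(a) therefore applies. We get $u=\one_{D_*}$, where $D_*=B_{r_-}\cup(\mathcal A\cap\{\Psi_*>0\})$. The boundaries converge to $\Gamma_*=\mathcal A\cap\{\Psi_*=0\}$. This set is the closure of the $G$-orbit of a continuous graph $\theta=\Theta(r)\in[0,\pi/m]$, $r_-<r<1$.

\emph{Every point $p$ of this graph inside $S$ is regular.} Near $p$ the graph is Lipschitz. Suppose that $b(p,\rho)$ is bounded as $\rho\to0$. Then a blow-up is a single sector. By Lemma \ref{lem:cones}(c), $\al>1$ and the sector is a half-plane, so $W(p,0+)=W_0$. Otherwise $\al=1$, and along a sequence of radii $|b|\to\infty$ and $b/|b|\to e$. By the sign property the rescaled sets tend to $\{e\cdot x>0\}$, and \eqref{eq:Wb} gives $W(p,0+)=-\infty$.

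Let $\Sigma$ consist of the points of $\Gamma_*$ on the axes with $r_-<r<1$, together with the origin if $r_-=0$. All other points of $\Gamma_*$ are regular, so $\Sigma\neq\emptyset$. Near these other points, Proposition \ref{prop:eps} and Lemma \ref{lem:high} give smooth convergence to a single arc. At a regular tip or valley this arc is orthogonal to the axis. Hence $\Sigma$ is closed.

\subsection{Step 3: blow-ups at the points of $\Sigma$}

Let $p\in\Sigma\setminus\{0\}$. If $\Theta(|p|)=0$, put $E=D_*$ and $\Phi=\Psi_*$. If $\Theta(|p|)=\pi/m$, put $E=\R^2\setminus(D_*\cup\Gamma_*)$ and $\Phi=-\Psi_*$. After a rotation, $p$ lies on the positive $x_1$-axis. On the circle of radius $r$, the set $E$ then consists of $m$ arcs of half-opening $\Theta_E(r)$, centered at the angles $2\pi l/m$. We have $\Theta_E(|p|)=0$, and $\Phi\ge0$ on the axis on both sides of $p$. Together with the symmetry, this bounds $b(p,\rho)$. So the blow-ups $(u_0,V_0)$ of $(\one_E,\Phi)$ at $p$ are cones.

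If $u_0$ depends on $x_2$, then Lemmas \ref{lem:jacobi}(a) and \ref{lem:cones}(d) show that $u_0=\one_{\{|x_2|<|x_1|\}}$. If not, then Lemma \ref{lem:cones}(b), the symmetry and the sign on the axis show that $u_0$ is constant and $V_0=0$.

If $p=0\in\Sigma$, then $b(0,\rho)=0$ by symmetry. A blow-up that is not radial consists of $m$ sectors of opening $\pi/m$, by Lemmas \ref{lem:jacobi}(a) and \ref{lem:cones}(c). A radial one has $u_0$ constant and $V_0=0$.

In both situations we call the first kind of blow-up a \emph{cross} and the second kind \emph{trivial}. By \eqref{eq:Wcone}, $W<0$ for a cross and $W=0$ for a trivial cone. So all blow-ups at $p$ are of the same kind.

Suppose that they are crosses. Then the rescalings of $\Gamma_*$ converge to the rays of the cross. By (F1), there is $\delta>0$ such that the cross has $W(x,\delta)<w_*$ at all points of its rays with $1/2\le|x|\le2$. By the continuity of $W$, Proposition \ref{prop:eps} applies to $D_j$, for large $j$, near each $q\in\Gamma_*\setminus\{p\}$ close to $p$, at the scale $\delta|q-p|$. Thus $\Gamma_*$ has curvature at most $C/|q-p|$ at $q$. The rescalings therefore converge in $C^1$ away from the origin, and the tangents of $\Gamma_*$ have limits at $p$. This gives the description in (2) and the first alternative in (3). It also shows that $p$ is isolated in $\Sigma$.

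Suppose that they are trivial. If $p\ne0$, Lemma \ref{lem:jacobi}(b) gives
\begin{align}\label{eq:cusp}
\Theta_E(r)=o\big(\big|r-|p|\big|\big)\quad\text{as }r\to|p|.
\end{align}
If $p=0$, the same lemma and the continuity of $\Theta$ show that $\Theta(r)$ tends to $0$ or to $\pi/m$ as $r\to0$. We define $E$ and $\Phi$ accordingly, so that $\Theta_E(r)\to0$.

\subsection{Step 4: trivial blow-ups}

We show that trivial blow-ups can occur only if $p=0$, $\Phi=-\Psi_*$ and $\Omega_*>0$. For small $\rho$ put
\begin{align*}
E_\rho=E\cap B_\rho(p),\qquad I(\rho)=\int_{E_\rho}K(p-y)\,dy,\qquad J(\rho)=\int_{E\setminus E_\rho}|p-y|^{-\al-2}dy.
\end{align*}
We have $|E_\rho|=o(\rho^2)$. On $B_\rho(p)$ write $\Phi=K*\one_{E_{2\rho}}-I(2\rho)+f_\rho$, where
\begin{align*}
f_\rho(x)=\lim_{R\to\infty}\int_{(E\cap B_R)\setminus E_{2\rho}}[K(x-y)-K(p-y)]\,dy\pm\frac{\Omega_*}2(|x|^2-|p|^2)
\end{align*}
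and the sign is the one in $\Phi=\pm\Psi_*$. Then $f_\rho(p)=0$. Since $\Delta K=\al^2|x|^{-\al-2}$, we have on $B_\rho(p)$
\begin{align*}
|\nabla^2f_\rho|\le C(1+J(2\rho)),\qquad\Delta f_\rho\ge cJ(2\rho)-C.
\end{align*}

\emph{The size of $f_\rho$.} Put $N_\rho=\rho|\nabla f_\rho(p)|+\rho^2(1+J(2\rho))$, so that $|f_\rho|\le CN_\rho$ on $B_\rho(p)$. By the sign property,
\begin{align}\label{eq:off}
f_\rho\le I(2\rho)\quad\text{on }B_\rho(p)\setminus E.
\end{align}
So the mean of $f_\rho^+$ over $B_\rho(p)$ is at most $I(2\rho)+o(N_\rho)$. By the bound on the Laplacian, this mean is at least $c\rho^2J(2\rho)-C\rho^2$. By Taylor's formula, it is also at least $c\rho|\nabla f_\rho(p)|-C\rho^2(1+J(2\rho))$. Combining the three bounds gives
\begin{align}\label{eq:N}
N_\rho\le C\mu_\rho,\qquad\mu_\rho:=I(2\rho)+\rho^2.
\end{align}

\emph{The energy of the thin part.} Let $E'=\{\,|r-|p||<\rho/2,\ |\theta|<\Theta_E(r)\}$. This set is contained in $E_\rho$, and in a rectangle with sides $2\rho$ and $2\delta\rho$, where $\delta\to0$ as $\rho\to0$. Also $|E_{\rho/2}|\le m|E'|$. At the endpoints of the arcs that form $E'$ we have $\Phi=0$. By \eqref{eq:N}, it follows that $K*\one_{E'}\le C\mu_\rho$ at these endpoints.

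Consider two of these arcs, with radii $r,r'$ and $\Theta_E(r)\le\Theta_E(r')$. On the first arc, the potential of the second is largest at $\theta=0$. At an endpoint of the first arc, it is at least half of that value. Ordering each pair of arcs in this way, we obtain
\begin{align*}
\iint_{E'\times E'}K(x-y)\le C\mu_\rho|E'|.
\end{align*}
For $\delta\le t\le1$, cut the rectangle into at most $C/t$ pieces of diameter at most $3t\rho$. By the Cauchy--Schwarz inequality, the pairs in $E'\times E'$ at distance at most $3t\rho$ have measure at least $ct|E'|^2$. Hence
\begin{align*}
\iint_{E'\times E'}K(x-y)\ge c\rho^{-\al}|E'|^2\int_\delta^1t^{-\al}dt.
\end{align*}
The last integral diverges as $\delta\to0$, because $\al\ge1$. Therefore $|E_{\rho/2}|=o(\rho^\al\mu_\rho)$.

\emph{Iteration.} Put $e(\rho)=\sup_{t\le\rho}|E_t|/t^2\le\pi$. Then $I(\rho)\le Ce(\rho)\rho^\ga$, and the last estimate gives
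\begin{align*}
e(\rho/2)\le o(1)\,\big(e(2\rho)+\rho^\al\big).
\end{align*}
It follows that $e(\rho)=o(\rho^\al)$, and so $I(\rho)=o(\rho^2)$. By \eqref{eq:N}, $J(0)<\infty$ and $\nabla f_\rho(p)=O(\rho)$. Hence, along a subsequence, $\rho^{-2}f_\rho(p+\rho x)$ converges uniformly on $B_1$ to $\ell\cdot x+\frac12Hx\cdot x$, where
\begin{align*}
H=\int_E\nabla^2K(p-y)\,dy\pm\Omega_*\mathrm{Id}.
\end{align*}
By \eqref{eq:off} this polynomial is nonpositive on $B_1$. Thus $H\le0$.

\emph{Conclusion.} Let $p\ne0$. Since $\nabla f_\rho(p)\to0$ and $\cD r^2=0$,
\begin{align*}
H_{11}=\lim_{\rho\to0}\cD f_\rho(p)=2\int_0^\infty\Big(\cD\int_0^{\Theta_E(t)}K_m(r,t,\theta)\,d\theta\Big)\Big|_{r=|p|}\,t\,dt.
\end{align*}
The set $E$ has positive measure, so Lemma \ref{lem:convex} gives $H_{11}>0$. This is a contradiction. If $p=0$, then $\operatorname{tr}H=\al^2J(0)\pm2\Omega_*\le0$, which forces the minus sign and $\Omega_*>0$.

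It follows that $\Gamma_*=\pa D_*$, and we have proved (1), (2) and (3).

\subsection{Step 5: the remaining claims}

Suppose that $\Omega_*=0$. By Step 4, all points of $\Sigma$ are crosses. So $\pa D_*$ is a finite union of $C^1$ arcs, and Lemma \ref{lem:chords} applies to $D_*$ in every direction. It shows that in each direction almost all chords have the same center. Thus $D_*$ is symmetric, up to a null set, about every line through its centroid $0$. This contradicts the fact that $u$ is not radial. Hence $\Omega_*>0$.

For (4), we show that if $m$ is large, every normalized monotone V-state has $r_->1/2$. If not, take V-states with $m_j\to\infty$ and $r_-\le1/2$. Their angular velocities are bounded by \eqref{eq:Om}. Their limit pair has $V=0$ on $\{1/2\le|x|\le1\}$ and $u=0$ outside $B_1$. By (F2), $W(P_+,0+)=0$. This contradicts Proposition \ref{prop:tips}, whose constant does not depend on $m$. Finally, if $0\notin\Sigma$, then $\Sigma$ is compact and discrete, hence finite. This completes the proof of Theorem \ref{thm:end}. \qed

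\end{document}
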